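\documentclass[11pt,oneside,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\rd}{\partial}
\newcommand{\ls}{\lesssim}
\newcommand{\lsa}{\lessapprox}
\newcommand{\vp}{\varphi}
\newcommand{\jap}[1]{\langle #1\rangle}
\newcommand{\cM}{\mathcal M}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cR}{\mathcal R}
\newcommand{\bD}{\mathbf D}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\sX}{\mathsf X}
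\newcommand{\sv}{\mathsf v}
\newcommand{\sr}{\mathsf r}
\newcommand{\sw}{\mathsf w}
\newcommand{\tp}{\tilde\phi}
\newcommand{\te}{\tilde e}
\newcommand{\tf}{\tilde f}

\begin{document}
\title[Nonlinear phase mixing in a confining potential]{Nonlinear phase mixing for the 1D Vlasov--Poisson system in a confining potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Vlasov--Poisson system on the line in the external potential $\Phi=\frac{x^2}2+\frac{\varepsilon x^4}2$, with $\varepsilon>0$ arbitrary. For small Gevrey data supported away from the bottom of the well, we prove that phase mixing persists for all time in the nonlinear problem. The solution converges weakly to a steady state, and the potential satisfies $\rd_t\vp=O(\jap t^{-5/2})$, which is the optimal rate. Chaturvedi and Luk had obtained $O(\jap t^{-2})$ for the linearized equation and small $\varepsilon$. The proof uses a scaling vector field which acts on both the distribution function and the force.
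\end{abstract}
\maketitle

\section{Introduction}
We are concerned with the system
\begin{equation}\label{eq:VP}
\rd_tf+v\rd_xf-(\Phi'+\rd_x\vp)\rd_vf=0,\qquad \vp(t,x)=\frac\mu2\iint|x-x'|f(t,x',v)\,dx'dv,
\end{equation}
for $f:[0,\infty)\times\R\times\R\to[0,\infty)$. Here $\mu=1$ for gravity and $\mu=-1$ for a plasma. Chaturvedi and Luk \cite{CL} studied the linearization at $f=0$ for a slightly anharmonic $\Phi$. They proved that $\rd_t\vp=O(\jap t^{-2})$, and proposed this as a step towards the nonlinear problem. We treat the nonlinear problem, globally in time.

\begin{theorem}\label{thm:main}
There is $s_0>1$ with the following property. Let $\varepsilon>0$, $\Phi(x)=\frac{x^2}2+\frac{\varepsilon x^4}2$, $0<c_s<1$ and $R_0\ge1$. There are $\eta_0,C>0$ such that if $f_0\geq 0$ satisfies
\begin{itemize}
\item $\operatorname{supp}f_0\subseteq\{c_s\le\frac{v^2}2+\Phi(x)\le c_s^{-1}\}$, and
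\item $\|f_0\|_{\mathcal G}:=\sup_\alpha R_0^{-|\alpha|}|\alpha|!^{-s_0}\|\rd^\alpha f_0\|_{L^\infty}\le\eta_0$,
\end{itemize}
then the solution of \eqref{eq:VP} with data $f_0$ obeys, for all $t\ge0$,
\begin{equation}\label{eq:main}
\sup_x|\rd_t\vp|+|\rd_t\rd_x\vp(t,0)|\le C\jap t^{-5/2}\|f_0\|_{\mathcal G},\qquad \sup_x|\rd_t\rd_x\vp|\le C\jap t^{-3/2}\|f_0\|_{\mathcal G}.
\end{equation}
Moreover, $f(t)$ converges weakly to a steady state $F(\frac{v^2}2+\Phi+\vp_\infty)$ of \eqref{eq:VP}, with $F$ continuous, and $\sup_x|\rd_x\vp-\rd_x\vp_\infty|\le C\jap t^{-3/2}\|f_0\|_{\mathcal G}$.
\end{theorem}

\begin{remark}[Normalization]
The potential in \cite{CL} is $\vp(t,x)-\vp(t,0)-x\rd_x\vp(t,0)$. By \eqref{eq:main}, its time derivative is $O(\jap x\jap t^{-5/2})$.
\end{remark}

\begin{remark}[Optimality of the rate]
If we multiply $f_0$ by a constant tending to $0$, then any bound of the form \eqref{eq:main} passes to the linearized equation. Let $r$ be the frequency of an orbit of $\Phi$, and $\theta$ the angle measured from its right turning point. Then $g(r)(1+\cos(\theta-rt))$ is a linear solution. Fix $x>0$, the turning point of the orbit $r=r_x$, with $g(r_x)\ne0$. The integral $\oint|x-x(\theta,r)|\cos\theta\,d\theta$ is a smooth function plus $(r-r_x)_+^{3/2}$ times a function that is smooth and non-zero near $r_x$. Hence $\rd_t\vp(t,x)=c\,t^{-5/2}\sin(r_xt+\frac\pi4)+o(t^{-5/2})$ with $c\ne0$, and the exponent $5/2$ cannot be improved.
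\end{remark}

\begin{remark}[What is not proved]
Our $s_0$ is close to $1$. We do not reach the index $3$, which is known to suffice on the torus \cite{IPWW}, and we prove no nonlinear result in finite regularity. As in \cite{CL}, the support must avoid the bottom of the well.
\end{remark}

\begin{remark}[Method of proof]
The force decays only like $t^{-3/2}$, and it oscillates in $x$ at frequency $t$. The vector field of \cite{CL} annihilates the phase $t\omega(H)$ of $f$, where $\omega(H)$ is the frequency at energy $H$. It does not annihilate the phase $t\omega(\Phi(x))$ of the force, so it cannot be iterated in the nonlinear problem. We use instead $\rd_t$ and $Z=t\rd_t-\omega\rd_\omega$, in coordinates chosen so that $Z$ acts on functions of $(t,x)$ and annihilates both phases.

The price is that $Z$ commutes with the linear flow only modulo $\rd_t$. We therefore use a Gevrey norm in which, at order $n\le t$, one $Z$ costs about $n$ times as much as one $\rd_t$. Low orders are controlled by decay estimates that lose derivatives. High orders are controlled by the smoothing in Poisson's equation. In between, where the echoes occur, we use a duality argument.
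\end{remark}

\subsection{Related results}

\subsection*{Linear phase mixing}
Mixing without a rate was shown in \cite{RS}, and rates for general integrable systems in \cite{MRV}. Had\v zi\'c, Rein, Schrecker and Straub \cite{HRSS} treated a $1+1$ dimensional radial model, allowing an elliptic point in the support. They found the rate $t^{-3/2}$ for the force, and $t^{-5/2}$ for the potential on one side of the elliptic point, and they traced these rates to the turning points. Thus the linear exponents in \eqref{eq:main} are already in their work. For linearizations at inhomogeneous steady states, see \cite{FHR,HS}.

\subsection*{Nonlinear phase mixing with trapped orbits}
For spherically symmetric data of size $\eta$ and finite regularity in a Kepler potential, Chaturvedi and Luk \cite{CL2} proved phase mixing up to time $\eta^{-1}(\log\frac1\eta)^{-2}$, and asked about global results for Gevrey data. Eo \cite{Eo} reached the echo time scale for the Einstein--Vlasov system near Schwarzschild. See also \cite{FRS} for the Vlasov--HMF model. We know of no earlier global result on nonlinear phase mixing of trapped orbits for Vlasov--Poisson. From \cite{CL2} we take the idea of using the full time-dependent energy as a coordinate.

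\subsection*{Landau damping and inviscid damping}
On the torus, nonlinear Landau damping is due to Mouhot and Villani \cite{MV}; see \cite{BMM,GNR,IPWW} for Gevrey classes and \cite{Bed} for the role of echoes. The shrinking Gevrey radius and the separation of transport terms from reaction terms come from these works. Coordinates adapted to a time average of the solution were used by Bedrossian and Masmoudi \cite{BM}. The bounds on the test function in Section~\ref{sec:middle} are a form of Kato smoothing \cite{Kato}.

\section{The Vlasov--Poisson system}
Let $\rho=\int f\,dv$, $j=\int vf\,dv$, and let $\mathfrak m$ be the total mass. From now on we subtract from $\vp$ the function $\frac\mu2\int x\rho\,dx$ of $t$. This does not change the dynamics, and it gives
\begin{equation}\label{eq:phys}
\vp_x=\mu\int_{-\infty}^x\rho-\frac{\mu\mathfrak m}2,\qquad \vp_t=-\mu\int_{-\infty}^xj,\qquad \vp_{tt}=\mu\int v^2f\,dv+\mu\int_{-\infty}^x\rho\,(\Phi'+\vp_x).
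\end{equation}
The subtracted function has derivative $-\frac12\vp_t(t,+\infty)$, so it suffices to prove the theorem for the new $\vp$. Since $|\vp_x|\le\mathfrak m/2$, the solution is global and smooth, with bounded support on bounded time intervals.

\begin{lemma}\label{lem:local}
If $\|f_0\|_{\mathcal G}\le1$, then on each bounded time interval $|\rd_{t,x,v}^\alpha f|\le C^{|\alpha|+1}|\alpha|!^{s_0}\|f_0\|_{\mathcal G}$.
\end{lemma}
\begin{proof}
Let $a_n=\max_{|\alpha|=n}\|\rd_{x,v}^\alpha f\|_{L^\infty}$. Along characteristics,
\[
a_n'\le Cna_n+C\sum_{i=1}^n\binom ni(1_{i\le3}+a_{i-1})a_{n-i+1}.
\]
Put $y_n=\zeta(t)^na_n/n!^{s_0}$ with $\zeta\le1$. Then $(\sum y_n)'\le(\zeta'/\zeta+C+C\sum y_n)\sum ny_n$, also for truncated sums. So $\sum y_n$ is non-increasing if $\zeta=e^{-C't}/(2R_0)$ with $C'$ large. Time derivatives are then bounded by induction, using the equation.
\end{proof}

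We choose absolute constants $1\gg\kappa\gg\delta\gg\gamma\gg\lambda>0$, in this order, and set
\[
s=1+\gamma,\qquad s_0=1+\gamma/2 .
\]
We then choose a large dyadic time $T_0$, put $\eta=C_0\|f_0\|_{\mathcal G}$ with $C_0$ large depending on $T_0$, and finally take $\eta_0$ small. Implicit constants never depend on $T_0$ or $\eta$. In an exponent $C\lambda$ or $C\gamma$, the constant $C$ depends only on the parameters chosen before $\lambda$ or $\gamma$, respectively. All fixed cutoffs in this and the next section are of Gevrey class $s_0$.

\section{The action-angle variables}

\subsection{First change of variables}
We first arrange that the true energy $H=\frac{v^2}2+\Phi+\vp$ is a fixed function of the coordinates. Let $\chi(y)$ equal $0$ where $\Phi\le c_s/8$ and $1$ where $\Phi\ge c_s/4$. For $\Phi(y)\le4/c_s$ and $|\phi|$ small, let $\sX(y,\phi)$ be the solution near $y$ of $\Phi(\sX)=\Phi(y)-\chi(y)\phi$. It is analytic in $\phi$. Define $x=X(t,y)$ by $X=\sX(y,\vp(t,X))$, and set
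\[
(\phi,e,q)(t,y)=(\vp,\vp_x,\vp_t)(t,X(t,y)).
\]
Define $w$, with the sign of $v$, by $H=\frac{w^2}2+\Phi(y)$. Thus $v^2=w^2-2(1-\chi)\phi$. We only use energies $H\ge c_s/3$, and there $w$ is bounded away from $0$ wherever $\chi\ne1$.

A dot denotes $\rd_t$ at fixed $(y,w)$. The chain rule and \eqref{eq:phys} give
\begin{equation}\label{eq:fields}
\begin{gathered}
X_y=\frac{\sX_y}{1-\sX_\phi e},\qquad\dot X=\sX_\phi\dot\phi,\qquad\phi_y=eX_y,\qquad e_y=\mu\rho X_y,\qquad q_y=-\mu jX_y,\\
\dot\phi=\frac q{1-\sX_\phi e},\qquad\dot e=-\mu j+\mu\rho\dot X,\qquad\dot q=\vp_{tt}-\mu j\dot X .
\end{gathered}
\end{equation}
Put $\sv=v/(wX_y)$, so that $dx\,dv=\sv^{-1}dy\,dw$. Since $H$ changes at the rate $q$ along characteristics, the Vlasov equation becomes
\begin{equation}\label{eq:Vy}
\dot f+\sv\,(w\rd_y-\Phi'\rd_w)f+q\Big(\mathsf k\,\rd_y+\frac{1-\mathsf k\Phi'}w\,\rd_w\Big)f=0,\qquad\mathsf k=\frac\chi{\Phi'-\chi'\phi}.
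\end{equation}
Note that $1-\mathsf k\Phi'$ vanishes near $w=0$. All coefficients are analytic in $(\phi,e)$.

\subsection{The reference field}
The force does not tend to zero, so it changes the frequencies of the orbits. We measure these with a smoothed average of the field over the distant past.

Fix $\psi\in C_c^\infty(\frac12,1)$ with integral $1$. For dyadic $\tau$, let $\ba_\tau=0$ if $\tau\le T_0$, and otherwise
\[
\ba_\tau(y)=\int\psi(t/\tau)\,(\phi,e)(t,y)\,\frac{dt}\tau .
\]
Let $m_1=\lceil10/\lambda^2\rceil$. Let $\psi_1$ be supported in $[0,1]$, with integral $1$ and vanishing moments of orders $1,\dots,m_1$. Let $\psi_2$, supported in $[\frac12,2]$, generate a dyadic partition of unity. With $\Omega_\tau=\tau^{2\lambda+\lambda^2}$, define
\[
\bb_\tau(y)=\int\psi_1(z)\,\ba_\tau(ye^{-z/\Omega_\tau})\,dz,\qquad(\bar\phi,\bar e)(t,y)=\sum_\tau\psi_2(t^{1-\lambda}/\tau)\,\bb_\tau(y),
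\]
and put $\tp=\phi-\bar\phi$, $\te=e-\bar e$. The reference $(\bar\phi,\bar e)$ vanishes for $t\le8T_0$. At later times $t$ it involves only $\tau\le t/8$.

One of our bootstrap assumptions will be that, for the relevant $\tau$,
\begin{equation}\label{B0}
|\ba_\tau-\ba_{\tau/2}|\le\eta\tau^{-7/4},\qquad|\rd_y\ba_\tau|\le1,\qquad|(y\rd_y)^{m_1}\ba_\tau|\le\eta\,\tau^{(2\lambda+\lambda^2/2)m_1}.
\end{equation}
By Taylor's formula, and by differentiating $\psi_1$, this gives $|\ba_\tau-\bb_\tau|\ls\eta\tau^{-5}$ and
\begin{equation}\label{eq:incr}
|(y\rd_y)^l(\bb_\tau-\bb_{\tau/2})|\le C^{l+1}\Omega_\tau^l\,l!^{s_0}\big(\sup|\ba_\tau-\ba_{\tau/2}|+\eta\tau^{-5}\big),\qquad|(y\rd_y)^l\rd_y\bb_\tau|\le C^{l+1}\Omega_\tau^l\,l!^{s_0}.
\end{equation}

\subsection{Second change of variables}
Let $\bar\sv$ be $\sv$ evaluated at $(\bar\phi,\bar e)$. Define $\omega(t,H)$ by $2\pi/\omega=\oint\bar\sv^{-1}\,dy/|w|$, the integral being over the curve of energy $H$. For the zero reference, and with $\Phi(x_+)=H$, this period is
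\[
\frac{2\pi}{\omega_0(H)}=4\int_0^{\pi/2}\big(1+\varepsilon x_+^2(1+\sin^2\theta)\big)^{-1/2}d\theta .
\]
Hence $\omega_0'>0$ for every $\varepsilon>0$. By \eqref{eq:incr}, $\omega-\omega_0$ is $O(\eta)$ in $C^2$. Using a cutoff in $H$, we modify $\omega$ outside $[c_s/2,2/c_s]$ so that it equals $\omega_0$ outside $(c_s/3,3/c_s)$.

Put $r=\omega(t,H)$. Let $u=u(t,y)$ be an odd function with $u_y>0$ such that $|u|=\omega(t,\Phi(y))$ where $\Phi(y)\ge c_s/4$. Where $\Phi(y)\le c_s/4$ we take it independent of $t$, and equal to $y$ near $0$. The quotient $(r^2-u^2)/w^2$ is smooth and positive. We can therefore define smooth coordinates $(u,p)$ and $(\sigma,r)$ by
\[
p=\operatorname{sign}(w)\sqrt{r^2-u^2},\qquad u=r\cos\sigma,\qquad p=-r\sin\sigma .
\]
From now on $\rd_t$ is taken at fixed $(u,p)$, and
\[
\Lambda=r\rd_r=u\rd_u+p\rd_p,\qquad Y=r^{-1}\rd_t .
\]
A function of $(t,y)$, or equivalently of $(t,u)$, is called a \emph{field}. Fields are defined on a fixed interval of $u$. The function $f$ will be supported in the interior of a fixed annulus $r_1\le r\le r_2$ on which $\omega$ was not modified.

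Let $\Omega=t^{2\lambda-\lambda^2}$. We call $c$ a \emph{reference function} if, for all $i,l\geq0$,
\begin{equation}\label{eq:ref}
|(t\rd_t)^i\Lambda^lc|\le C^{i+l+1}\Omega^{(l-20)_+}(i+l)!^{s_0},\qquad|(t\rd_t)^i\Lambda^l\rd_\sigma c|\le C^{i+l+1}\Omega^l(i+l)!^{s_0}.
\end{equation}

\begin{lemma}\label{lem:ref}
Assume \eqref{B0}. Then $\bar\phi,\bar e,y,w$, the entries of the Jacobian matrix of $(y,w)\mapsto(u,p)$ and of its inverse, and fixed Gevrey functions of these, are reference functions. For any such $c$, the function $t\rd_tc$ satisfies the first bound in \eqref{eq:ref} with $\Omega^{(l-20)_+}$ replaced by $\varkappa\,\Omega^l$, where $\varkappa=\eta t^{-7/4+C\lambda}$. The same is true of $t\dot r$, $t\dot\sigma$ and $t\dot u/u$. If $|\ba_\tau-\ba_{\tau/2}|\ls\eta\tau^{-2+C\lambda}$, one can take $\varkappa=\eta t^{-2+C\lambda}$.
\end{lemma}
\begin{proof}
At time $t$ we have $\tau\approx t^{1-\lambda}$, so $\Omega_\tau\ls\Omega$. Summing \eqref{eq:incr} gives the claims for $(\bar\phi,\bar e)$, with $y\rd_y$ in place of $\Lambda$ and with $30$ in place of $20$, because $\sum\tau^{-7/4}\Omega_\tau^{30}<\infty$.

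In the integral defining $\omega$, parametrize the arcs near $y=0$ by $y$. Then $H$-derivatives do not fall on the reference there, while away from $y=0$ the operator $y\rd_y$ controls $\rd_y$. So $\omega$ obeys the same bounds, with $\rd_H$ as the derivative. The coordinate changes are built from $\omega$ by composition, inversion, and the divided difference $(r^2-u^2)/w^2$. By the Fa\`a di Bruno formula these operations preserve the Gevrey bounds, up to the loss of a few of the $30$ derivatives. Finally, $u=y$ near $0$, so $y\rd_y$ and $u\rd_u$ differ by a factor that obeys the same bounds.
\end{proof}

\subsection{The equations in the new variables}\label{sec:eqs}
We will work on intervals $t\in[T/8,T]$. There the letter $c$ denotes a reference function \emph{frozen at time $T$}, which may change from one occurrence to the next. The letter $\sr$ denotes a function with the bounds of $t\rd_tc$ in Lemma~\ref{lem:ref}, such as the error made by freezing. Every coefficient of our equations is analytic in $(\phi,e,q)$. It thus has a convergent expansion
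\begin{equation}\label{eq:expand}
c+c\tp+c\te+cq+\sr+(\text{terms at least quadratic in }\tp,\te,q,\sr).
\end{equation}
Also $\dot k=\rd_tk+t^{-1}\sr\Lambda k$ for every field $k$.

Dividing \eqref{eq:Vy} by the coefficient of $\rd_\sigma$ gives
\begin{equation}\label{eq:V}
\rd_\sigma f+AYf+B\Lambda f=0 .
\end{equation}
Here $A=\bar A+\tilde A$, where $\bar A(\sigma,r)>0$ is the first term in the expansion \eqref{eq:expand} of $A$, and $B$ is $q+\sr/t$ times a coefficient of the form \eqref{eq:expand}. The definition of $\omega$ says exactly that $\oint\bar A\,d\sigma=2\pi$. We also write \eqref{eq:V} as
\begin{equation}\label{eq:L}
Lf=S,\qquad L=\rd_\sigma+\bar AY,\qquad S=-\tilde AYf-B\Lambda f .
\end{equation}

Define the fields
\[
\varrho[g]=\int g\,\frac{dp}r,\qquad\cM[g](u)=\iint_{r\cos\sigma<u}g\,\frac{d\sigma\,dr}r .
\]
Then $\Lambda\cM[g]=\varrho[g\cos\sigma]$. Write $dx\,dv=\cJ\,d\sigma\,dr/r$. The first term in the expansion of $\cJ$ is $\bar\cJ=\bar A/\omega_H$. By \eqref{eq:phys} and \eqref{eq:fields},
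\begin{equation}\label{eq:moments}
e=\mu\cM[\cJ f]-\frac{\mu\mathfrak m}2,\qquad q=-\mu\int^ujX_u\,du',\qquad j=\int f\,w\,w_p\,dp .
\end{equation}
The weight $ww_p$ is a reference function and is odd in $\sigma$.

\section{The commuting vector fields}

\subsection{The norms and the bootstrap assumptions}
Set
\[
Z=t\rd_t-\Lambda,\qquad D=\rd_t^bZ^a,\qquad n=|D|=a+b .
\]
These operators map fields to fields. They commute with $\rd_\sigma$, $Y$, $\Lambda$, $\varrho$ and $\cM$. Define
\[
W_D(t)=t^{\lambda n}\,n!^s\,M_n^a,\qquad M_n=t^\lambda\min(n,t)^s,\qquad|g|_n(t)=\max_{|D|\le n}\frac{\|Dg(t)\|_{L^\infty}}{W_D(t)} .
\]
If $D$ is split into $D'$ and $D''$ with $|D'|=i$, then $W_{D'}W_{D''}\le\binom ni^{-s}W_D$. The Leibniz rule gives
\begin{equation}\label{eq:prod}
\frac{\|D(g_1g_2)\|_{L^\infty}}{W_D}\le\sum_{i=0}^n\binom ni^{-\gamma}|g_1|_i\,|g_2|_{n-i}.
\end{equation}
Since $\sum_i\binom ni^{-\gamma}\ls1$, each $|\cdot|_n$ is an algebra norm, uniformly in $n$. Reference functions satisfy $|Dc|\ls(Ct^{-\lambda^2})^nW_D$.

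Commuting $\rd_t$ or $\rd_u$ past $D$ replaces $Z$ by $Z\pm1$. Expanding $(Z\pm1)^a$ costs only a constant, because lowering $a$ by one divides $W_D$ by at least $n$. We use this without comment. In particular
\begin{equation}\label{eq:shift}
|\rd_tg|_n\ls t^\lambda(n+1)^s|g|_{n+1},\qquad|Zg|_n\ls t^\lambda(n+1)^sM_{n+1}|g|_{n+1},
\end{equation}
and $\Lambda=t\rd_t-Z$ is estimated through these two.

Our bootstrap assumptions, for some $T_*\ge8T_0$, are \eqref{B0} for $\tau\le T_*/2$ and
\begin{align}
|f|_n&\le\eta,\label{B1}\\
\max\big(|\tp|_n,\,|\te|_n,\,t|q|_n\big)&\le\eta\,t^{-5/4},\label{B2}
\end{align}
for all $n\geq0$ and $1\le t\le T_*$. By \eqref{B2}, the energy of a particle changes by $O(\eta)$, so the support of $f$ stays in the annulus. From now on we fix $T\in[8T_0,T_*]$, work on $[T/8,T]$, and put
\[
N=T^\kappa .
\]

\subsection{Commutation property}
Let $\theta=\int_0^\sigma\bar A\,d\sigma'$ be the usual angle. Then $\vartheta=\theta-\sigma$ is a periodic reference function. Put
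\[
Z_1=Z+(Z\vartheta)Y,\qquad D_1=\rd_t^bZ_1^a .
\]

\begin{lemma}\label{lem:conv}
The operator $D_1$ commutes with $L$. Moreover
\[
D_1=D+\sum_{1\le l\le i\le a}\binom ai c_{i,l}\,\rd_t^{b+l}Z^{a-i},
\]
where the $c_{i,l}$ are polynomials in $r^{-1}$ and the $Z$-derivatives of $\vartheta$. If $n\le T$, then for each $i\geq1$,
\begin{equation}\label{eq:conv}
\sum_l\binom ai|c_{i,l}|\,W_{\rd_t^{b+l}Z^{a-i}}\le(CT^{-\lambda^2}n^{-\gamma})^i\,W_D .
\end{equation}
The same statements hold with the roles of $Z$ and $Z_1$ exchanged in the expansion.
\end{lemma}
\begin{proof}
We have $[Z_1,L]=(Z\bar A-\rd_\sigma Z\vartheta)Y=0$. Since $Y$ commutes with $Z$ and $\vartheta$, we have the identity of formal series $Z_1=e^{-\vartheta Y}Ze^{\vartheta Y}$. Hence $Z_1^a=\sum_i\binom ai\big(e^{-\vartheta Y}Z^ie^{\vartheta Y}\big)Z^{a-i}$, where $Z^i$ acts only on the exponential. The inverse formula has $-\vartheta$ in place of $\vartheta$.

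Put $m=i-l$. Since $|Z^k\vartheta|\le C^k\Omega^{k-1}k!^{s_0}$ for $k\ge1$, the Fa\`a di Bruno formula gives $|c_{i,l}|\le C^i\Omega^m(m+1)!^\gamma\,i!/l!$. The ratio of the weights is at most $C^iM_n^{-i}T^{-\lambda m}((n-m)!/n!)^s$. So the term $(i,l)$ contributes at most
\[
\Big(\frac{Cn}{M_n}\Big)^l\Big(\frac{Cn\Omega}{M_nT^\lambda}\Big)^mW_D .
\]
Now use $M_n\gtrsim T^\lambda n^s$.
\end{proof}

\subsection{Oscillation at the turning points}
\begin{lemma}\label{lem:osc}
Let $k$ be a field. For all $\sigma_1,\sigma_2\in[0,2\pi]$,
\[
\Big|\int_{\sigma_1}^{\sigma_2}(\Lambda k)\,g\,d\sigma\Big|\ls T^{-1/2}\|\Lambda k\|\,\|g\|+\|k\|\big(T^{1/2}\|g\|+\log T\,\|\rd_\sigma g\|\big),
\]
where the norms are suprema in $\sigma$. The same holds after integration in $(t,r)$, with suprema in $\sigma$ of dual Lebesgue norms in $(t,r)$. The suprema for $k$, $\Lambda k$ and $\rd_\sigma g$ may be taken with the weight $|\cos\sigma|^{1/2}$.
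\end{lemma}
\begin{proof}
Estimate the part $|\sin\sigma|\le T^{-1/2}$ directly. On the rest, write $\Lambda k=-\cot\sigma\,\rd_\sigma k$ and integrate by parts. This produces $k\,(\cot\sigma\,\rd_\sigma g-g/\sin^2\sigma)$ and boundary terms $k\,g\cot\sigma$.
\end{proof}

\section{Decay for $\vp_t$}\label{sec:low}

In this section we allow polynomial losses in the number of derivatives. On $[T/8,T]$ we write
\begin{align*}
g=O(T^{-d})\quad&\text{if }\ |g|_m\le C\eta\,T^{-d}(T^\lambda m)^C\ \text{ for all }m\ge1,\\
g=O_*(T^{-d})\quad&\text{if }\ |g|_m\le C_m\eta\,T^{-d+C\lambda}\ \text{ for each }m\geq 1 .
\end{align*}
By \eqref{eq:shift}, $\rd_t$ and $Z$ preserve these bounds, and $\Lambda$ costs a factor $T$. Lemma~\ref{lem:three}, Lemma~\ref{lem:structure} and Proposition~\ref{prop:dt} hold with either meaning of $O$.

\subsection{Decay of the oscillating part}
\begin{lemma}\label{lem:three}
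Let $k=O(T^{-d})$ be a field.
\begin{enumerate}
\item If $g,\rd_\sigma g=O(1)$, then $\int_{\sigma_1}^{\sigma_2}c\,(\rd_tk)\,g\,d\sigma$ and $\cM[c\,(\rd_tk)\,g]$ are $O(T^{-d-1/2})$.
\item If $g,\rd_\sigma g=O(T^{-d})$, then $\varrho[c\,\rd_tg]=O(T^{-d-1/2})$.
\item If $g=O(T^{-d})$, then $\cM[\rd_tg]=O(T^{-d-1})$. Likewise $\int^u\rd_tk=O(T^{-d-1})$, if $k$ vanishes at the left end of the interval.
\end{enumerate}
\end{lemma}
\begin{proof}
Apply $D$, use \eqref{eq:prod}, and write $\rd_t=t^{-1}(Z+\Lambda)$. The terms with $Z$ gain $T^{-1}$. For the terms with $\Lambda$, (1) is Lemma~\ref{lem:osc} at fixed $r$, and (3) follows from $\Lambda\cM[g]=\varrho[g\cos\sigma]$ and $\Lambda\int^uk=uk$. For (2), estimate the part $|p|\le T^{-1/2}$ directly. On the rest use $p\Lambda=r^2\rd_p+u\rd_\sigma$ and integrate by parts in $p$.
\end{proof}

Let $f^\circ=\frac1{2\pi}\oint\bar Af\,d\sigma$ and $\tf=f-f^\circ$. Suppose that, for some $d\in[\frac54,\frac32]$,
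\begin{equation}\label{eq:hyp}
\tp,\ \te,\ tq=O(T^{-d}).
\end{equation}
Then $S=O(T^{-d})$ and $\rd_\sigma f=O(1)$. Let $\cI g$ be the periodic solution of $\rd_\sigma\cI g=g-\frac{\bar A}{2\pi}\oint g\,d\sigma$ with $\oint\bar A\,\cI g\,d\sigma=0$, and put $\cI_1g=-r^{-1}\cI(\bar Ag)$. These operators commute with $\rd_t$ and are bounded in each $|\cdot|_m$.

\begin{lemma}\label{lem:structure}
We have $\rd_tf^\circ=O(T^{-d})$. For every fixed $l\geq1$,
\begin{equation}\label{eq:structure}
\tf=\rd_t^l\,\cI_1^l\tf+\sum_{i<l}\rd_t^i\,\cI_1^i\,\cI S=\rd_t^l\,\cI_1^l\tf+O(T^{-d}).
\end{equation}
\end{lemma}
\begin{proof}
Integrating \eqref{eq:L} in $\sigma$ gives $Yf^\circ=\frac1{2\pi}\oint S\,d\sigma$. Hence $\tf=\rd_t\cI_1\tf+\cI S$, and we iterate.
\end{proof}

\begin{proposition}\label{prop:dt}
Assume \eqref{eq:hyp}. There are pairs of fields $k_1=O(T^{-3/2})$ and $k_2=O(T^{-d-1/2})$ such that
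\begin{equation}\label{eq:dt}
(\dot\phi,\dot e)=\rd_t^2k_1+\rd_tk_2+O(T^{-2d}).
\end{equation}
The field $j$ has the same form, and $q=\rd_tO(T^{-5/2})+O(T^{-2d})$.
\end{proposition}
\begin{proof}
Let $f^\natural=\oint\cJ f\,d\sigma/\oint\cJ\,d\sigma$ be the average of $f$ with respect to the true area element, and let $\xi=\cM[\cJ(f-f^\natural)]$.

\emph{Step 1: the field $\xi$.} Let $k$ be any of $\tilde A$, $tB$ and $\cJ-\bar\cJ$, and let $g,\rd_\sigma g=O(1)$. By \eqref{eq:expand}, $k$ is a sum of terms $c\cdot(\text{field})$ of size $T^{-d}$, of $\sr$, and of $O(T^{-2d})$. Write $k\rd_tg=\rd_t(kg)-(\rd_tk)g$. Parts (1) and (3) of Lemma~\ref{lem:three} give
\begin{equation}\label{eq:kg}
\int_{\sigma_1}^{\sigma_2}c\,k\,\rd_tg\,d\sigma=\rd_tO(T^{-d})+O(T^{-d-1/2}),\qquad\cM[c\,k\,\rd_tg]=O(T^{-d-1/2}).
\end{equation}
Now $S=-\tilde AYf-tB\rd_tf+BZf$. Hence $\cI S=\rd_tO(T^{-d})+O(T^{-d-1/2})$, and \eqref{eq:structure} with $l=3$ and Lemma~\ref{lem:three}(3) give
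\[
\cM[\bar\cJ\tf]=\rd_tk_0+O(T^{-d-1/2}),\qquad k_0=\rd_t^2\cM[\bar\cJ\,\cI_1^3\tf]=t^{-1}(Z+\Lambda)\cM[\bar\cJ\,\rd_t\cI_1^3\tf].
\]
By Lemma~\ref{lem:three}(2) and (3), $k_0=O(T^{-3/2})$. Next, $f^\natural-f^\circ=\oint(\cJ-\bar\cJ)\tf\,d\sigma/\oint\cJ\,d\sigma$. So \eqref{eq:structure} with $l=1$ and \eqref{eq:kg} show that $\xi-\cM[\bar\cJ\tf]=O(T^{-d-1/2})$. Therefore
\[
\dot\xi=\rd_t^2k_0+\rd_tO(T^{-d-1/2})+O(T^{-2d}).
\]

\emph{Step 2: the orbit average.} We use two exact identities that do not involve the reference. Write $\oint$ for the integral with respect to $dy/|w|$ at fixed $H$. The first identity comes from \eqref{eq:moments}, and the second is the conservation of mass:
\[
\mu\dot e=\dot\xi+\iint_{y'<y}\big(f^\natural(\sv^{-1})^{\displaystyle\cdot}+\sv^{-1}\dot f^\natural\big)dy'dw,\qquad\dot f^\natural\oint\sv^{-1}=-f^\natural\oint(\sv^{-1})^{\displaystyle\cdot}-\rd_H\oint\sv^{-1}qf .
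\]
Here $(\sv^{-1})^{\displaystyle\cdot}$ and $q$ are linear in $\mathbf d=(\dot\phi,\dot e)$, and $\mathbf d=O(T^{-d})$. We may replace $f^\natural$ by $f^\circ$, and each coefficient by the first term of its expansion, at the cost of $O(T^{-2d})$. The term with $\rd_H$ then takes the form
\[
\cM[c\Lambda g]=\varrho[cg\cos\sigma]-\cM[g\Lambda c],\qquad g=\oint c\,qf\,d\sigma .
\]
As in \eqref{eq:kg}, $\oint cq\tf\,d\sigma=\rd_tO(T^{-d-1})+O(T^{-d-3/2})$. By Lemma~\ref{lem:three}(2) and (3), this part of $g$ contributes $O(T^{-d-3/2})$. We conclude that
\[
\dot e=\mu\dot\xi+\cK_1\mathbf d+O(T^{-2d}).
\]
The operator $\cK_1$ is built from $\varrho$, $\cM$, $\oint$ and multiplication by frozen functions, and it is linear in $f^\circ$, which it does not differentiate. Its norm in each $|\cdot|_m$ is therefore at most $C\eta$.

\emph{Step 3: inversion.} By Lemma~\ref{lem:three}(2), $\rho=\varrho[cf^\circ]+O(T^{-1/2})$. So \eqref{eq:fields} gives
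\[
j=-\mu\dot e+\varrho[cf^\circ]\dot\phi+O(T^{-2d}),\qquad\dot\phi=\cK_0\dot e+\cK_2\dot\phi+O(T^{-2d}),
\]
where $\cK_0$ is bounded and independent of $t$, and $\cK_2$ has norm at most $C\eta$. A Neumann series yields $\mathbf d=\mathcal T\dot\xi+O(T^{-2d})$, with $\mathcal T$ bounded. The operator $\mathcal T$ depends on $t$ only through $f^\circ$, so $[\rd_t,\mathcal T]$ is $O(T^{-d})$. This proves \eqref{eq:dt} with $k_1=\mathcal Tk_0$, and the claim for $j$ follows.

For $q$, use \eqref{eq:moments} and $\int^u\rd_t(ck)=t^{-1}(Z+\Lambda)\int^uck$. This gains $T^{-1}$ in the terms coming from $k_1$ and $k_2$.
\end{proof}

\subsection{Improving the bootstrap assumptions at low order}
\begin{proposition}\label{prop:low}
The following hold.
\begin{enumerate}
\item For derivatives of order at most $2N$, \eqref{B2} holds at $t=T$ with $\eta/2$ in place of $\eta$.
\item For all dyadic $\tau\le T_*$, \eqref{B0} holds and $|\ba_\tau-\ba_{\tau/2}|\ls\eta\tau^{-2+C\lambda}$. In particular $\sr=O_*(T^{-2})$.
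\item Each of $\tp$, $\te$, $tq$, $j$ and $\Lambda q$ has the form $\rd_tk+O_*(T^{-2})$, for a field $k=O_*(T^{-3/2})$.
\end{enumerate}
\end{proposition}
\begin{proof}
We integrate \eqref{eq:dt} in time at fixed $y$, and then average against $\psi$. The average of $\rd_tk_1$ gains $T^{-1}$ by an integration by parts. Thus
\begin{equation}\label{eq:avg}
|(\phi,e)-\rd_tk_1-\ba_\tau|\ls\eta\,T^{1-2d+C\lambda}\qquad\text{for dyadic }\tau\in[T/4,T].
\end{equation}
Put $g=(\tp,\te)-\rd_tk_1-k_2$. We need the following observation.

\emph{If $|g|\ls\eta T^{-d'+C\lambda}$, $g=O_*(1)$ and $\rd_tg=O_*(T^{-d'-1})$, where $d'\le 2$, then $g=O_*(T^{-d'})$.} Derivatives containing $\rd_t$ are already controlled. For $Z^ag$ at $t=T/8$, apply the Landau--Kolmogorov inequality along the forward integral curves of $Z$, which stay in the domain. We interpolate between order $0$ and an order larger than $2a/\lambda$. Then we propagate to later times with $\rd_tZ^a=(Z+1)^a\rd_t$.

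Now take $d=5/4$, as \eqref{B2} allows. Then $q=O(T^{-5/2})$ and $\rd_tg=O(T^{-5/2})$. By \eqref{eq:avg} with $\tau\le T/2$, and by \eqref{B0}, also $|g|\ls\eta T^{-3/2+C\lambda}$. The observation gives $\tp,\te=O_*(T^{-3/2})$.

To prove (1), choose $\kappa$ so small that all the losses $(2NT^\lambda)^C$ in this step are at most $T^{1/8}$. Then (1) follows for $q$, for derivatives containing $\rd_t$, and for $Z^a$ with $a\le2/\lambda$. For $Z^a$ with $a>2/\lambda$, propagate from $t=T/8$. There \eqref{B2} gives at most $8^{5/4-\lambda a}\le\frac14$ times the bound allowed at time $T$.

We can now apply Proposition~\ref{prop:dt} again, with $d=3/2$ and $O_*$. Then \eqref{eq:avg} with $T=\tau$ gives $|\ba_\tau-\ba_{\tau/2}|\ls\eta\tau^{-2+C\lambda}$ for $\tau\geq8T_0$. Smaller $\tau$ are covered by the choice of $C_0$ in Section~\ref{sec:end}. Consequently $|g|\ls\eta T^{-2+C\lambda}$ and $\rd_tg=O_*(T^{-3})$. The observation gives (3) for $\tp$ and $\te$. For the other fields, (3) is in Proposition~\ref{prop:dt}, since $\Lambda q=-\mu ujX_u$.

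It remains to check the last two bounds in \eqref{B0}. By \eqref{eq:fields}, $|\rd_y\ba_\tau|\ls\eta$. On fields, $y\rd_y=c'(t\rd_t|_y-Z)$, where $c'$ obeys the first bound in \eqref{eq:ref} up to the loss of a few derivatives. Apply this repeatedly under the integral defining $\ba_\tau$, and integrate $t\rd_t|_y$ by parts each time. We obtain
\[
(y\rd_y)^l\ba_\tau=\sum_{i\le l}\int_{\tau/2}^\tau c'_{l,i}\,Z^i(\phi,e)\,\frac{dt}\tau,\qquad|c'_{l,i}|\ls_l\Omega^{l-i}.
\]
This is $\ls_l\eta\tau^{2\lambda l}$, which suffices because $\tau>T_0$.
\end{proof}

\begin{proposition}\label{prop:lowf}
For $1\le|D|\le2N$ we have $|Df(T)|\le2^{-\lambda}\eta W_D(T)$. For $|D|\le15$ we have $|Df|\ls\eta$.
\end{proposition}
\begin{proof}
We have $LD_1f=D_1S$. By \eqref{B1}, \eqref{B2} and \eqref{eq:shift}, $|S|_{2N}\le\eta T^{-9/8}$. Integrate along the characteristics of $L$ from time $T/8$, and use Lemma~\ref{lem:conv} at both ends. Since $W_D(T/8)\le8^{-\lambda}W_D(T)$, we get $|Df(T)|\le(8^{-\lambda}+CT^{-\lambda^2})\eta W_D(T)$.

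For $|D|\le15$, the same integration shows that $\|D_1f\|_{L^\infty}$ increases by at most $C\eta T^{-1/8+C\lambda}$ on $[T/8,T]$. The functions $\vartheta$ for consecutive intervals differ by a function of type $\sr$. All these increments are summable, and the first $20$ derivatives of $\vartheta$ under $Z$ are bounded.
\end{proof}

\section{Estimates at high order}

\subsection{The weighted norms}
Integrals in $t$ are now over $[T/8,T]$. For a function on the annulus, let $\|g\|=\sup_\sigma\|g\|_{L^2(dt\,dr)}$. For a field, let $\|k\|=\|k\|_{L^2(dt\,du)}$. Regarded as a function on the annulus, a field has norm $\ls|\cos\sigma|^{-1/2}\|k\|$ on each slice $\sigma=\text{const}$, and norm $\ls\|k\|$ in $L^2(dt\,d\sigma\,dr)$. Bounds for expressions containing a high derivative of a field are meant in both of these senses. The operators $\varrho$ and $\cM$ map $L^2(dt\,d\sigma\,dr)$ to $L^2(dt\,du)$.

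For $|D|=n$ define
\[
h=h_n=\frac{2T}{\lambda\max(n,1)},\qquad\tilde h=\max(h,\sqrt h),\qquad\sw_n=(n+1)^{20}\,T^{\min(\lambda(n-N)_+,100)},
\]
\[
\bD g=\frac{\sw_n\,e^{\lambda n(T-t)/2T}}{W_D(T)}\,Dg,\qquad[g]_n=\max_{|D|\le n}\|\bD g\| .
\]
Finally put
\[
\cN_n=[\tp]_n+[\te]_n+T[q]_n,\qquad\cX=\eta T^{30}+\sup_n\big([f]_n+T^\delta\tilde h_n\cN_n\big).
\]
This is finite by Lemma~\ref{lem:local}, because $s_0<s$. We prove the following.

\begin{proposition}\label{prop:high}
$\cX\le2\eta T^{30}$.
\end{proposition}

Let $\varsigma=\kappa\gamma/8$. Derivatives of order $n<N$ contribute at most $\eta T^5$ to $\cX$, by \eqref{B1} and \eqref{B2}. So it suffices to show, for $n=|D|\ge N$, that
\begin{equation}\label{eq:goal}
\|\bD f\|\ls T^{-\varsigma}\cX,\qquad T^\delta\tilde h\,\big\|\bD(\tp,\te,Tq)\big\|\ls(\eta+T^{-\varsigma})\cX .
\end{equation}

We call a term \emph{negligible} if it is $\ls T^{-10}\cX$, and we usually omit such terms. Terms in which the high derivative falls on a reference function are negligible, since $[c]_n\ls T^2$. Also $W_D(t)\le e^{-\lambda n(T-t)/T}W_D(T)$. By \eqref{B1} and \eqref{B2}, everything located at $t\le T/2$ is therefore negligible when $n\ge N/2$. So we may cut off near $t=T/8$, and ignore boundary terms there.

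The proof of \eqref{eq:prod} gives
\begin{equation}\label{eq:para}
\|\bD(g_1g_2)\|\ls\sum_{i\le n/2}\binom ni^{-\gamma/2}\big(|g_1|_i\,[g_2]_{n-i}+[g_1]_{n-i}\,|g_2|_i\big),
\end{equation}
where $|\cdot|_i$ is maximized over $t$. Half of the exponent $\gamma$ has been spent on the ratio $\sw_n/\sw_{n-i}$. For $n\ge T$ that ratio is bounded, and we keep the full exponent. In the same way, \eqref{eq:conv} holds for the normalized derivatives with $(Cn^{-\gamma/2})^i$ on the right, when $N\le n\le T$. The analogue of \eqref{eq:shift} also holds.

Let $J=\lceil200/(\kappa\gamma)\rceil$. For $N\le n\le T^2$, the terms with $i>J$ in \eqref{eq:para} and in \eqref{eq:conv} are negligible. The remaining low-order factors can be estimated by Proposition~\ref{prop:low}. Each term with $1\le i\le J$ carries the factor $N^{-\gamma/2}=T^{-4\varsigma}$.

We write $\lsa$ for an inequality up to a factor $CT^{C\gamma}$. For $n\le T^{1.01}$, one $\rd_t$ costs $\lsa n$ and one $Z$ costs $\lsa n^2$.

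\subsection{Estimates for $f$}
Suppose that $\rd_\sigma F+AYF+B\Lambda F=S_1+S_2$, or that $LF=S_1+S_2$. Let $E(\sigma)$ be the square of the norm of $e^{(T-t)/h}F$ in $L^2(dt\,dr/r)$. The flux at $t=T$ has a good sign, and $|YA|+|\Lambda B|\ll1/h$. Hence $E'+E/(Ch)\ls\sqrt E\,\|e^{(T-t)/h}(S_1+S_2)(\sigma)\|_{L^2}$. By periodicity in $\sigma$, with all norms carrying the exponential weight,
\begin{equation}\label{eq:energy}
\|F\|\ls h\|S_1\|+\tilde h\,\sup_\sigma|\cos\sigma|^{1/2}\|S_2(\sigma)\|_{L^2}.
\end{equation}

\emph{The case $N\le n\le T$.} We use $LD_1f=D_1S$. By \eqref{eq:para} and \eqref{B2},
\[
[S]_n\lsa\cN_n+(T^{-5/4}n+T^{-9/4}n^2)\cX .
\]
Multiplied by $h$, this is $\lsa T^{-\delta}\cX$. Now \eqref{eq:energy} and Lemma~\ref{lem:conv} give the first bound in \eqref{eq:goal}.

\emph{The case $n\ge T$.} We apply $D$ to \eqref{eq:V} and keep the full transport operator on the left. The term in which $i\ge1$ derivatives fall on $\bar A$ contributes, relative to $[f]_n$, at most
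\[
C^i\binom ni\Omega^{i-1}i!^{s_0}M_n^{-i}\Big(\frac{(n-i+1)!}{n!}\Big)^s\ls\frac n{M_n}\Big(\frac{C\Omega}{M_n}\Big)^{i-1}.
\]
So for any $g$, and any $n\ge N$, the normalized commutator satisfies
\begin{equation}\label{eq:commA}
\big\|[D,L]g\big\|\ls\frac n{M_n}[g]_n .
\end{equation}
For $n\geq T$ this is $\ls T^{-\gamma}h^{-1}[g]_n$.

The terms with $1\le i\le n/2$ derivatives on $\tilde A$ or $B$ carry the total factor $n^{-\gamma}$. By \eqref{B2} and \eqref{eq:shift} they are $\lsa n^{-\gamma}n^sT^{-5/4}\cX\ls T^{-1/4}h^{-1}\cX$. The terms with $i>n/2$ are $\lsa\cN_n$, and we put them in $S_2$. Then \eqref{eq:energy} again gives the first bound in \eqref{eq:goal}.

\subsection{Estimates for the fields when $n\ge T^{0.97}$}
Let $k$ be one of $\tp,\te,q$. By \eqref{eq:phys}, \eqref{eq:fields} and \eqref{eq:moments}, $\rd_tk$ and $\rd_uk$ are expressed through $f$ and the fields, with no derivatives. Write $D=\rd_tD'$, or $D=(t\rd_t-\Lambda)D'$ if $b=0$. Comparing the weights, and putting $n_0=n\min(n,T)/T$, we find for every $n\geq N$
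\begin{equation}\label{eq:gain}
\|\bD k\|\lsa n_0^{-1}\big(\|\nabla_{t,u}\bD'k\|+h^{-1}\|\bD'k\|\,1_{n\le T^{1.01}}\big),\qquad\|\bD k\|\lsa n_0^{-1}(\cX+\cN_n).
\end{equation}
Here the first bound is for $n\le T^{1.01}$. The second holds for all $n$, because it is obtained by differentiating $D'k$ before the weight is inserted. For $n\ge T^{1.01}$, the second bound gives \eqref{eq:goal}.

Let $T^{0.97}\le n\le T^{1.01}$. Then $n_0\ge T^{0.94}$, $\tilde h\ls T^{0.03}$ and $\cN_n\ls T^{0.01}\cX$. So \eqref{eq:gain} suffices for $\tp$ and $\te$. It also shows that $[\tp]_n+[\te]_n+[q]_n\lsa T^{-0.3}\cX$: we use it at orders above $T^{0.7}$, and the definition of $\cX$ at lower orders.

For $q$ we need a little more smoothing. We use the averaging lemma of DiPerna and Lions \cite{DL}:
\begin{quote}
If $g,g_0,g_1\in L^2(\R^3)$, $\rd_tg+v\rd_xg=g_0+\rd_vg_1$ and $\psi_0\in C_c^\infty(\R)$, then $\|\int g\psi_0\,dv\|_{H^{1/4}(\R^2)}\ls\|g\|_{L^2}+\|g_0\|_{L^2}+\|g_1\|_{L^2}$.
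\end{quote}
Let $\bar X_y$ and $\bar v$ be $X_y$ and $v$ evaluated at the frozen reference. In the bi-Lipschitz coordinates $(\int\bar X_y\,dy,\bar v)$, the operator $L$ is a positive multiple of a Vlasov operator with bounded force. A function on $[T/8,T]$ can be continued beyond both ends by the flow of $L$ and then cut off. So the lemma shows that $\|\varrho[F]\|_{H^{1/4}}+\|\cM[F]\|_{H^{1/4}}\ls\|F\|_{L^2}+\|LF\|_{L^2}$.

We apply this to the normalized derivatives of $cf$ of order less than $n$. For these, the right side is $\lsa T^{0.01}\cX$, by \eqref{eq:commA} and \eqref{eq:para}. The formulas for $q_y$ and $\dot q$ then give
\[
\nabla_{t,u}\bD'q=g_1+g_2,\qquad\|g_1\|_{H^{1/4}}\lsa T^{0.01}\cX,\qquad\|g_2\|\lsa T^{-0.29}\cX .
\]
Here $g_2$ collects the terms that contain one of $\tp,\te,q,\sr$ as a factor. Mollifying at the scale $T^{-1/2}$, we obtain
\[
\|\nabla_{t,u}\bD'q\|\ls T^{1/2}\|\bD'q\|+T^{-1/8}\|g_1\|_{H^{1/4}}+\|g_2\|\lsa T^{-0.11}\cX .
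\]
By \eqref{eq:gain}, $\tilde hT\|\bD q\|\lsa T^{0.03+0.06-0.11}\cX$. This proves \eqref{eq:goal} in this range.

\subsection{Estimates for the fields when $N\le n\le T^{0.97}$}\label{sec:middle}
Now $T^{0.03}\ls h\ls T^{1-\kappa}$. Put $\cN=T^{-\delta}\cX/h$, so that $\cN_{n+1}\ls\cN$. We must show that
\begin{equation}\label{eq:goal2}
\|\bD(\tp,\te,Tq)\|\ls(\eta+T^{-\varsigma})\cN .
\end{equation}
We abbreviate $[\,\cdot\,]_n$ to $[\,\cdot\,]$. By \eqref{eq:fields}, $[\rd_t\tp]\lsa\cN/T$. Integration against the exponential weight gives $\|\bD\tp\|\lsa(h/T)\cN$, which is enough for $\tp$.

For $\te$ and $q$ we separate frequencies. Let
\[
K=\max(T^{-\delta},\,n^2T^{\delta-1}),\qquad\ell=\begin{cases}1&\text{if }n\le T^{1/2-\delta},\\h&\text{otherwise.}\end{cases}
\]
Then $K\le n$ and $\ell\ls T^{1/2+\delta}$. Let $P$ be a smooth average over the preceding times, at the scale $1/K$. Let $\Pi_1$ be a smooth average over the dilations $u\mapsto ue^{-z}$ with $0\le z\le T^{\delta-1}$. Then $1-\Pi_1=T^{\delta-1}\Lambda\Pi_1'$ with $\Pi_1'$ bounded. Put $\Pi=1-(1-\Pi_1)^4$. It commutes with $D$, and $\|\Lambda^i\Pi\|\ls_iT^{(1-\delta)i}$.

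\subsubsection*{Step 1: high frequencies in time}
We have $[\Lambda\te]\lsa\cX$. Use $t\rd_t=Z+\Lambda$ for $\te$. Then use the formula for $\dot e$ to bound $j$, and finally $t\rd_t=Z+\Lambda$ for $q$, with $\Lambda q=-\mu ujX_u$. This gives
\begin{equation}\label{eq:j}
[\rd_t\te]+[j]+T[\rd_tq]\lsa(n^2\cN+\cX)/T .
\end{equation}
Hence
\begin{equation}\label{eq:step1}
\|(1-P)\bD(\te,Tq)\|\lsa\frac{n^2\cN+\cX}{KT}+\frac\cN{Kh}\ls T^{-\delta}\cN .
\end{equation}

\subsubsection*{Step 2: high frequencies in space}
From \eqref{eq:fields}, \eqref{eq:expand} and \eqref{eq:para} we have
\begin{equation}\label{eq:ident}
Tq=\rd_t(Tc\tp)+\mathcal E_1,\qquad\Lambda(c\tp)=c\tp+c\te+\mathcal E_2,\qquad\Lambda(c\tp+c\te)=\varrho[cf]+\mathcal E_3,
\end{equation}
where $[\mathcal E_1]+[\mathcal E_2]\lsa T^{-3/2}\cN$ and $[\mathcal E_3]\lsa\cX/h$.

By \eqref{eq:V}, $[\rd_\sigma(cf)]\lsa n\cX$. Test $(1-\Pi_1)\varrho[\bD(cf)]$ against a field in $L^2$, move $1-\Pi_1$ onto that field, and apply Lemma~\ref{lem:osc}. The result is
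\[
\|(1-\Pi_1)\bD\varrho[cf]\|\lsa T^\delta(T^{-1/2}+h^{-1})\cX .
\]
Each further factor $1-\Pi_1$ gains $T^{\delta-1}$ and lets us use one of the last two identities in \eqref{eq:ident}. So for $g\in\{\tp,\te,Tc\tp\}$,
\begin{equation}\label{eq:highx}
(1-\Pi)\bD g=\Lambda k,\qquad\|\Lambda k\|+T^{1-\delta}\|k\|\lsa\cY:=T^{4\delta-1}(1+hT^{-1/2})\cN .
\end{equation}
Since $\|P\rd_t\|\ls K$, the first identity in \eqref{eq:ident} now gives
\begin{equation}\label{eq:step2}
\|P(1-\Pi)\bD(\te,Tq)\|\lsa(1+K)\cY+T^{-3/2}\cN\ls T^{-\delta}\cN .
\end{equation}
In the last inequality we used that $K\le T^{0.95}$, and that $h\ls T^{1/2+\delta}$ if $K>1$.

\subsubsection*{Step 3: the test functions}
By \eqref{eq:moments},
\begin{equation}\label{eq:lin}
\te=\cM[cf]+\mathcal E_4,\qquad q=\cM[c_qf]+\mathcal E_5,
\end{equation}
where $c_q$ is frozen and odd in $\sigma$. By \eqref{eq:para} and \eqref{B1}, $[\mathcal E_4]\ls(\eta+T^{-\delta})\cN$. Also
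\[
T[\mathcal E_5]\lsa T^{-1/2}([j]+\cN)+T^{-1}\cX\lsa T^{-\delta}\cN .
\]
Here we used $[j]\ls\cX$ if $h\le T^{0.4}$, and \eqref{eq:j} otherwise.

It remains to estimate $P\Pi\bD\cM[c_qf]$ and $T^{-1}P\Pi\bD\cM[cf]$. We fix $u=u_0$ and pair them with a function $\alpha_0(t)$ supported in $t\le T$, with $\|\alpha_0\|_{L^2}\le1$. Expand by the Leibniz rule, and convert $D$ to $D_1$ by Lemma~\ref{lem:conv}. Each conversion term contains a factor $\rd_t$. We move it onto $\alpha_0$, which gains $1/n$ in the weights. We are left with boundedly many integrals
\begin{equation}\label{eq:pair}
\iiint\mathbf F\,\alpha(t)\,\beta(\sigma,r)\,dt\,d\sigma\,\frac{dr}r .
\end{equation}
Here $\mathbf F$ is a normalized derivative $D_1'f$ of order $n-O(J)$, for which we use the exponential weight of order $n$. The function $\beta$ is a frozen coefficient times $\Pi$ applied, in the variable $u_0$, to the indicator of $\{u<u_0\}$.

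Let $\nu$ be the variable dual to $t$, and $z=h^{-1}-i\nu$. In each integral, $\alpha$ is supported in $t\le T$ and
\[
|\hat\alpha|\ls_l\mathsf m\,\jap{\nu/K}^{-l}|\hat\alpha_0|\quad\text{for every }l,
\]
where either $\mathsf m=1$ and $\beta$ is odd in $\sigma$, or $\mathsf m=\min(1,|z|)$. Indeed, derivatives of $c_q$ are odd. The conversion terms have the factor $z/n$, with $K\le n$, and the terms for $\te$ have the factor $1/T\ls\min(1,|z|)$.

Let $G$ solve $(-L+\bar A/(rh))G=\alpha\beta$, with $G=0$ for $t\ge T$. Then \eqref{eq:pair} equals the integral of $G$ against the normalized $D_1'S$. Explicitly,
\[
\hat G=\hat\alpha\,\cR\,\Gamma,\qquad\cR=\frac1{1-e^{-2\pi z/r}},\qquad\Gamma=\int_\sigma^{\sigma+2\pi}e^{-z(\theta(\sigma')-\theta(\sigma))/r}\,\beta(\sigma',r)\,d\sigma'.
\]
We claim that
\begin{equation}\label{eq:G}
\begin{gathered}
\|G\|+\|\rd_tG\|+\|\rd_\sigma G\|\lsa\ell^{1/2},\qquad\|\rd_t^2G\|+\|\rd_\sigma\rd_tG\|\lsa(1+K)\ell^{1/2},\\
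\|\Lambda G\|\lsa\ell^{3/2},\qquad\|\Lambda^iG\|\ls_iT^{2+(1-\delta)i}.
\end{gathered}
\end{equation}

To see this, consider first $|z|\le z_0$, where $z_0$ is a small constant. Then $\cR$ and its $r$-derivatives are $O(1/|z|)$, while $\mathsf m\,\Gamma=O(|z|)$. So these frequencies contribute as if $\ell=1$. If $n\le T^{1/2-\delta}$, the other frequencies are suppressed by an arbitrary power of $K=T^{-\delta}$.

For $|z|\ge z_0$ we have $|\Gamma|\lsa1/|z|$, because $\beta$ has bounded variation in $\sigma$. Also $|1-e^{-2\pi z/r}|\gtrsim h^{-1}+\operatorname{dist}(\nu/r,\mathbb Z)$, so that
\[
\|\cR\|_{L^2(dr)}\ls h^{1/2},\qquad|\cR|\ls h,\qquad|\Lambda^i\cR|\ls(h|z|)^i|\cR| .
\]
Plancherel's theorem and the equation for $G$ give the first line of \eqref{eq:G}. For $\Lambda G$ we use in addition that $\int|\Lambda\beta|\,d\sigma\lsa(|r-|u_0||+T^{\delta-1})^{-1/2}$, whose norm in $L^2(dr)$ is logarithmic. For $\Lambda^iG$ we use that $hK\ls T^{0.97+\delta}$ when $n>T^{1/2-\delta}$. The bounds \eqref{eq:G} persist when $G$ is multiplied by a frozen coefficient.

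\subsubsection*{Step 4: the nonlinear terms}
We convert $D_1'S$ back to the derivatives $D$, and expand it by \eqref{eq:para} and \eqref{eq:expand}. When $f$ is the low-order factor, we write $\Lambda=t\rd_t-Z$ and $f=f^\circ+\tf$. Let $\mathbf F$, $\mathbf E$ and $\mathbf Q$ denote normalized derivatives of order $n-O(J)$ of $f$, of one of $\tp,\te,Tq$, and of $q$, respectively. Let $D'$ have order at most $J+1$. Up to frozen coefficients and a factor $t/T$, there are four types of terms:
\begin{enumerate}
\item[(a)] $(D'\tilde A)(Y+\frac1{rh})\mathbf F$ and $(D'B)\Lambda\mathbf F$;
\item[(b)] terms of size $\lsa T^{-3/2}\cN$, which come from the quadratic parts of $\tilde A$ and $B$, and from $\rd_tf^\circ$;
\item[(c)] $\mathbf E\,D'\tf$;
\item[(d)] $\mathbf Q\,ZD'f^\circ$.
\end{enumerate}
We show that (a), (b) and (c), integrated against $G$, are $\ls T^{-\delta}\cN/T$.

For (a), integrate by parts in $t$ or in $r$. The term $(D'B)\,\mathbf F\,\Lambda G$ is $\lsa T^{-5/2}\ell^{3/2}\cX$. The other terms have the form $k'\,\mathbf F\,G'$, where $G'$ is $G$ or $\rd_tG$. By Proposition~\ref{prop:low}(3), $k'$ is a sum of terms $c\,\rd_tk$, with fields $k=O_*(T^{-3/2})$, and of $O_*(T^{-2})$. Write $\rd_t=t^{-1}(Z+\Lambda)$ and apply Lemma~\ref{lem:osc} with $g=c\,\mathbf FG'$. The total is
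\[
\lsa\big(T^{-2}\ell^{1/2}+T^{-5/2}n\ell^{1/2}+T^{-5/2}\ell^{3/2}\big)\cX\ls T^\delta\Big(\frac{h\ell^{1/2}}T+\frac{\ell^{1/2}}{T^{1/2}}+\frac{h\ell^{3/2}}{T^{3/2}}\Big)\frac\cN T .
\]
The bracket is $\ls T^{-\kappa}$ if $\ell=1$, and $\ls T^{-1/5}$ otherwise.

The terms (b) give $\lsa T^{-3/2}\ell^{1/2}\cN\ls T^{-1/5}\cN/T$.

For (c), consider first $\Pi\mathbf E$. We use \eqref{eq:structure} with $l=\lceil20/\delta\rceil$. Its remainder is of type (b). In the main term, write each of the $l$ time derivatives as $t^{-1}(Z+\Lambda)$, and integrate the $\Lambda$'s by parts. Each $\Lambda$ costs $T^{1-\delta}$ on $G\,\Pi\mathbf E$, and each $Z$ costs $T^{C\lambda}$ on $\cI_1^l\tf$. So this term is negligible.

For $(1-\Pi)\mathbf E$ we use \eqref{eq:highx}. In the case of $Tq$ we first use \eqref{eq:ident}, and move $\rd_t$ onto $G\,D'\tf$; the term $\mathcal E_1$ is of type (b). Lemma~\ref{lem:osc} and \eqref{eq:G} give the bound
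\[
\lsa T^\delta\cY\,\ell^{1/2}\Big(T^{-1/2}+\frac KT\Big)=T^{5\delta}(1+hT^{-1/2})\,\ell^{1/2}\Big(T^{-1/2}+\frac KT\Big)\frac\cN T .
\]
If $\ell=1$, the factor in front of $\cN/T$ is $\ls T^{5\delta-\kappa}$. Otherwise $h\ls T^{1/2+\delta}$ and $K/T\ls T^\delta h^{-2}$, so the factor is $\ls T^{7\delta}(T^{-1/4}+h^{-3/2})\ls T^{-0.04}$.

\subsubsection*{Step 5: the stationary part}
In (d) we may freeze $ZD'f^\circ$ at $t=T$. By Lemma~\ref{lem:structure}, the error is $\lsa T^{-1/2}\ell^{1/2}\cN/T$. For the test functions belonging to $\te$ we have $\|G\|\lsa h/T$, so their terms (d) are $\lsa T^{-\kappa}\cN/T$. For $q$ we need a resolvent bound.

\begin{lemma}\label{lem:LAP}
Let $\mathsf b(\sigma,r)$ be Lipschitz, with compact support in $r$. Suppose that the frozen coefficient in $\beta$ has Lipschitz norm $O(1)$. For each $\nu$, the functional
\[
k(u)\longmapsto\mathsf m\iint\cR\,\Gamma\,\mathsf b\;k(r\cos\sigma)\,d\sigma\,dr
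\]
has norm $\ls_{\mathsf p}\|\mathsf b\|_{\mathrm{Lip}}$ on $L^{\mathsf p}$ for $\mathsf p>2$, and norm $\ls T^\lambda\|\mathsf b\|_{\mathrm{Lip}}$ on $L^2$.
\end{lemma}
\begin{proof}
For $|z|\le z_0$ the kernel is bounded, so let $|z|\ge z_0$. Then $|\Gamma|\ls1/|z|$, $|\rd_\sigma\Gamma|\ls1$, and $|\Gamma(\sigma,r)-\Gamma(\sigma,r')|\ls|z||r-r'|^{1/2}$. Hence $\Gamma$ is H\"older continuous, uniformly in $z$. Put
\[
\Theta(r)=\oint\Gamma\,\mathsf b\,k(r\cos\sigma)\,d\sigma=\sum_\pm\int_{|u|<r}\frac{(\Gamma\mathsf b)(\pm\arccos\frac ur,r)}{\sqrt{r^2-u^2}}\,k(u)\,du .
\]
The kernel here is H\"older continuous in $r$ with values in $L^{\mathsf p'}(du)$, since $\mathsf p'<2$. So $\Theta$ has a H\"older norm $\ls\|\mathsf b\|_{\mathrm{Lip}}\|k\|_{L^{\mathsf p}}$.

Use $x=1/r$ as the variable. The range of integration is covered by $O(|z|)$ intervals of length $O(1/|z|)$, each centred at the real part of a pole $x_i$ of $\cR$. On such an interval, $\cR=(2\pi z(x-x_i))^{-1}+O(1)$. By H\"older continuity, each interval contributes $O(1/|z|)$ times the H\"older norm of $\Theta$. This proves the first bound. The norm on $L^1$ is $\ls h\|\mathsf b\|_{\mathrm{Lip}}$. Interpolation with $\mathsf p=2+\lambda$ gives the bound on $L^2$.
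\end{proof}

Among the terms (d) for $q$ there is one principal term. In it, no derivative has fallen on a coefficient or on $f^\circ$, and no conversion term has been used. It has $\mathbf Q=\bD q$ and $\mathsf b=c\,Zf^\circ(T,r)$. By Proposition~\ref{prop:lowf} and $\Lambda=t\rd_t-Z$, we have $\|\mathsf b\|_{\mathrm{Lip}}\ls\eta$. Every other term carries a factor $T^{-4\varsigma}$, and its coefficients are bounded by $T^{C\lambda}$. By Lemma~\ref{lem:LAP} and Plancherel's theorem, such a term is $\ls T^{-2\varsigma}\cN/T$.

The principal term defines an operator $\cK$ on fields. It is causal, and it is a Fourier multiplier in $t$. By Lemma~\ref{lem:LAP}, its symbol has norm $\ls\eta$ from $L^\infty_u$ to $L^\infty_u$, and norm $\ls\eta T^\lambda$ from $L^2_u$ to $L^\infty_u$. So $\|\cK^i\|\le T^\lambda(C\eta)^i$ on $L^2(dt\,du)$. Collecting \eqref{eq:step1}, \eqref{eq:step2}, \eqref{eq:lin} and Steps 4 and 5, we have shown that
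\[
\|\bD\te\|\ls(\eta+T^{-\varsigma})\cN,\qquad T\|(1-\cK)\bD q\|\ls T^{-2\varsigma}\cN ,
\]
with the norms taken over $t\le T$. By causality we may sum the Neumann series on this half-line. This gives $T\|\bD q\|\ls T^{\lambda-2\varsigma}\cN$. We have proved \eqref{eq:goal2}, and with it Proposition~\ref{prop:high}.\qed

\subsection{Closing the argument}\label{sec:end}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $t\le8T_0$ the reference vanishes. By Lemma~\ref{lem:local}, $f,\phi,e,q$ are then Gevrey functions of class $s_0$ and size $C(T_0)\|f_0\|_{\mathcal G}$ in the new variables. Since $s>s_0$, we can choose $C_0$ so that \eqref{B1} and \eqref{B2} hold on $[1,8T_0]$ with $\eta/2$. We can also arrange that, for $\tau\le8T_0$, \eqref{B0} holds and $|\ba_\tau-\ba_{\tau/2}|\le\eta\tau^{-2}$.

Suppose that the bootstrap assumptions hold up to $T_*$, and let $8T_0\le T\le T_*$. Proposition~\ref{prop:low}(2) gives \eqref{B0} for $\tau\le T_*$, so the coordinates extend beyond $T_*$. The norm $\|f\|_{L^\infty}$ is conserved. Propositions~\ref{prop:low} and~\ref{prop:lowf} improve \eqref{B1} and \eqref{B2} for $|D|\le2N$.

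For $n=|D|>2N$ we have $\sw_n=(n+1)^{20}T^{100}$. We apply the one-dimensional Sobolev inequality in $t$, and in $r$ or $u$. For $f$ we use $\Lambda=t\rd_t-Z$, and for the fields we use \eqref{eq:fields}. This involves two more derivatives, and it costs at most $Cn^5T^5$. Proposition~\ref{prop:high} then gives
\[
|Df(T)|+|D(\tp,\te,q)(T)|\le\eta\,T^{-10}W_D(T).
\]
So \eqref{B1} and \eqref{B2} are improved by a fixed factor. By Lemma~\ref{lem:local} and $s_0<s$, the suprema over $n$ in these assumptions are continuous in $t$. Hence the assumptions hold for all time.

We now remove the losses $T^{C\lambda}$ from the decay rates. Take $d=3/2$ in Proposition~\ref{prop:dt}. The remainders there are smaller than the main terms by a factor $T^{-1/2+C\lambda}$. The main term $k_1=\mathcal Tk_0$, and its derivatives of order at most $5$, involve at most $15$ derivatives of $f$ and of the reference functions. These are bounded without loss, by Proposition~\ref{prop:lowf} and \eqref{eq:ref}. The same bounds make $\mathcal T$ bounded in the unweighted norms of order $5$. So $|Dk_1|\ls\eta T^{-3/2}$ for $|D|\le5$, and therefore
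\[
|j|\ls\eta T^{-3/2},\qquad|q|\ls\eta T^{-5/2}.
\]
At $x=0$ we have $u=0$, so $\rd_t=t^{-1}Z$ on fields there. Hence $|j(t,0)|\ls\eta T^{-5/2}$. Since $\vp_{tx}=-\mu j$, and $j$ vanishes outside the region considered, \eqref{eq:main} follows.

By Proposition~\ref{prop:low}(2), $\ba_\tau$ converges at the rate $\tau^{-2+C\lambda}$. By \eqref{eq:avg}, $(\phi,e)$ converges at the rate $\eta t^{-3/2}$. So does $X$, and $\vp_{xx}$ is bounded. Therefore $\vp$ converges locally uniformly to some $\vp_\infty$, and $|\rd_x\vp-\rd_x\vp_\infty|\ls\eta\jap t^{-3/2}$.

Finally, $\rd_tf^\circ=O_*(T^{-3/2})$, and changing the freezing time changes $f^\circ$ by $O_*(T^{-2})$. So $f^\circ$ converges uniformly to a continuous function of the limiting energy. By \eqref{eq:structure} with $l=1$, and $\rd_t=t^{-1}(Z+\Lambda)$, the function $\tf$ tends weakly to $0$. Thus $f\rightharpoonup F(\frac{v^2}2+\Phi+\vp_\infty)$. Passing to the limit in the first formula of \eqref{eq:phys} shows that this limit is a steady state of \eqref{eq:VP}.
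\end{proof}

\end{document}
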